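\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[Geometric rigidity for toral automorphisms]{Geometric rigidity of invariant measures\\ for toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Measure rigidity, toral automorphism, zero entropy, smooth stabilizer}
\subjclass[2020]{37A44, 37C40, 37D20, 28A80}

\begin{abstract}
Let $A,B$ be totally irreducible hyperbolic automorphisms of $\T^d$, and let $\mu,\nu$ be ergodic measures for $A,B$ which are neither atomic nor Lebesgue. We prove that if $f$ is a real-analytic diffeomorphism and $f\mu\not\perp\nu$, then $f$ is affine, and its linear part conjugates $B$ to a matrix commuting with $A$. No assumption on entropy is needed. If the entropy is positive, the linear part conjugates a power of $B$ to a power of $A$, and there is a local version for $C^\infty$ maps.

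Consequently, the analytic diffeomorphisms preserving $\mu$ form a virtually abelian group of affine maps, which is virtually cyclic when the entropy is positive. Furthermore, $\mu$ is singular to every invariant measure of every analytic diffeomorphism that has no affine iterate.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

A hyperbolic automorphism of $\T^d=\R^d/\Z^d$ has a vast number of ergodic measures. We ask how much of the automorphism, and of the affine structure of the torus, is remembered by any one of them. Write $f\mu$ for the push-forward of $\mu$ by $f$. For which maps $f$ can $f\mu$ share part of its mass with an invariant measure of the same automorphism, or of another one? Atomic measures and Lebesgue measure remember almost nothing, and have to be set aside.

The question descends from Furstenberg's $\times2,\times3$ problem. On the circle, Rudolph \cite{Rudolph} and Johnson \cite{Johnson} showed that a jointly ergodic measure of positive entropy for two multiplicatively independent integers is Lebesgue. Hochman \cite{H12} discovered that this rigidity is geometric. If $\mu,\nu$ are ergodic measures of intermediate dimension for two such integers, then $f\mu\perp\nu$ for every $C^2$ diffeomorphism $f$. For a single integer, non-singularity confines $f'$ to a discrete set. He raised two further problems: extending these results to hyperbolic toral automorphisms, where his method did not appear to apply directly, and removing the entropy assumption. A pointwise form of his first result was proved by Hochman and Shmerkin \cite{HS}.

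In higher dimensions most of what is known concerns linear maps. Rigidity of positive entropy measures for commuting automorphisms is due to Katok and Spatzier \cite{KS} and to Einsiedler and Lindenstrauss \cite{EL}. There are also equidistribution theorems in the style of Host \cite{Host}, for example \cite{MP,Algom,Htor}. The last of these does not need commutation, but assumes positive entropy and multiplicatively independent eigenvalues. For nonlinear maps of $\T^2$, Brown \cite{Brown} and Brown and Rodriguez Hertz \cite{BRH} studied the diffeomorphisms preserving certain ergodic measures of Anosov maps.

Less is known without an entropy assumption. Measures invariant under large groups of automorphisms were classified in \cite{BFLM,BQ}. Recently Hochman \cite{H26} proved density of typical orbits for commuting maps in zero entropy, and Tong \cite{Tong} treated generic pairs of expanding circle maps.

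\subsection{Statement of results}

A matrix in $GL_d(\Z)$ is \emph{hyperbolic} if it has no eigenvalue of modulus $1$. It is \emph{totally irreducible} if each of its positive powers has irreducible characteristic polynomial over $\Q$. For $d=2$ the first property implies the second. Throughout the paper, $A,B\in GL_d(\Z)$ have both properties, and invariant measures are probability measures.

\begin{thm}\label{thm:main}
Let $\mu$ be a non-atomic $A$-ergodic measure, and let $\nu$ be a $B$-ergodic measure other than Lebesgue measure. Let $f$ be a real-analytic diffeomorphism of $\T^d$ with $f\mu\not\perp\nu$. Then
\[
f(x)=Lx+\tau,\qquad L\in GL_d(\Z),
\]
and $L^{-1}BL$ commutes with $A$. Moreover:
\begin{enumerate}
\item If $\mu$ has positive entropy, then $L^{-1}B^bL=A^a$ for some non-zero $a,b\in\Z$.
\item If $\mu$ has zero entropy, then $\tau$ is rational.
\end{enumerate}
\end{thm}

The theorem has content even when $f$ is the identity. If $AB\ne BA$, then apart from periodic orbits and Lebesgue measure, every $A$-ergodic measure is singular to every $B$-ergodic measure.

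We do not prove the conclusion of (1) in zero entropy. That would exclude non-atomic zero entropy measures which are ergodic for two independent commuting matrices, and this is the toral form of Furstenberg's problem. The theorem shows that this linear, commuting case is the only one left.

In positive entropy the argument is local and needs only smoothness. Write $\alpha\sim\beta$ if $\alpha^a=\beta^b$ for some non-zero integers $a,b$.

\begin{thm}\label{thm:smooth}
Let $\mu$ be $A$-ergodic with positive entropy, and let $\nu$ be $B$-ergodic and not Lebesgue. Let $U\subseteq\T^d$ be open, let $f:U\to\T^d$ be $C^\infty$, and suppose that $f(\mu|_E)\ll\nu$ for a set $E\subseteq U$ with $\mu(E)>0$. Then for $\mu$-a.e.\ $x\in E$:
\begin{enumerate}
\item All derivatives of $f$ of order at least two vanish at $x$.
\item In eigenbases of $A$ and $B$, the entry of $Df(x)$ corresponding to eigenvalues $\alpha$ and $\beta$ is zero unless $\alpha\sim\beta$.
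\end{enumerate}
If in addition $U$ is connected and $f$ is an analytic local diffeomorphism, then $Df$ is a constant matrix $L$, and $L^{-1}BL$ commutes with $A$.
\end{thm}

A single relation $\alpha^a=\beta^b$ makes $A^a$ and $B^b$ conjugate over $\Q$, by total irreducibility. So if no non-zero powers of $A$ and $B$ are conjugate, then $f\mu\perp\nu$ for every local $C^\infty$ diffeomorphism $f$.

\begin{cor}\label{cor:stab}
Let $\mu$ be an $A$-ergodic measure which is neither atomic nor Lebesgue. The analytic diffeomorphisms preserving $\mu$ form a virtually abelian group of affine maps. If $\mu$ has positive entropy, the powers of $A$ have finite index in this group.
\end{cor}

\begin{cor}\label{cor:other}
Let $\mu$ be as in Corollary \ref{cor:stab}, and let $g$ be an analytic diffeomorphism of $\T^d$ such that no $g^n$, $n\geq1$, is affine. Then every $g$-invariant measure is singular to $\mu$.
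\end{cor}

No hyperbolicity is required of $g$. Finally, rigidity survives when the two automorphisms are conjugated separately.

\begin{cor}\label{cor:conj}
Let $S=\varphi A\varphi^{-1}$ and $T=\psi B\psi^{-1}$, where $\varphi,\psi$ are $C^\infty$ diffeomorphisms. Suppose that some non-atomic singular measure is ergodic for both $S$ and $T$. If it has positive entropy for $S$, then non-zero powers of $A$ and $B$ are conjugate over $\Q$. If $\varphi,\psi$ are analytic then, whatever the entropy, non-zero powers of $S$ and $T$ commute.
\end{cor}

\subsection{Methods}

We do not use the scenery flow of \cite{H12}. In positive entropy its place is taken by \emph{cubes}, that is, configurations
\[
y+\omega_1w_1+\dots+\omega_Kw_K,\qquad \omega\in\{0,1\}^K .
\]
Long disjoint stretches of a typical orbit are independent up to a subexponential factor. By the box argument of Erd\H{o}s \cite{Erdos}, the $\mu$-typical points therefore contain many small cubes, and $f$ carries these to approximate cubes of $\nu$-typical points. A non-zero Fourier coefficient of $\nu$ then forces some edge $w_k$ to have a $B$-orbit of very low complexity. This step is in the spirit of the convolution theorem of Lindenstrauss, Meiri and Peres \cite{LMP}. Subexponential dependence is also exploited, in a different way, in \cite{Tong}.

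There are few such edges, and this forces $D^2f$ to vanish. It also forces the entries of $B^nDf$ to have expansions with boundedly many terms in powers of the eigenvalues of $A$. An argument like Haj\'os's lemma, which says that multiples of $(1+z)^m$ cannot be sparse, finishes the proof.

In zero entropy we use the fact that, at most scales, the mass of a small ball does not depend on its shape. The distribution of directions from a typical point to its neighbours is therefore respected by every non-singular diffeomorphism. Poincar\'e recurrence places these directions in Lyapunov subspaces, and analyticity turns this into the preservation of linear foliations. Invariant measures on projective bundles are a standard tool, going back to Furstenberg; compare \cite{BRH}.

\subsection{Related questions}

Analyticity enters the zero entropy argument in an essential way, and hyperbolicity is used throughout.

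\begin{problem}
Does part (1) of Theorem \ref{thm:smooth} hold for diffeomorphisms when $\mu$ is non-atomic and has zero entropy?
\end{problem}

\begin{problem}
Does Theorem \ref{thm:smooth} hold for totally irreducible automorphisms which have eigenvalues of modulus $1$?
\end{problem}

\subsection{Organization}

Section \ref{sec:main} states four propositions and deduces the results above from them. Section \ref{sec:cubes} proves the two which concern positive entropy, and Section \ref{sec:zero} proves the two which concern zero entropy. We use \cite{Walters} as a general reference for entropy.

\section{Main elements of the proofs}\label{sec:main}

\subsection{Notation}

From now on $\mu$ is a non-atomic $A$-ergodic measure of entropy $h$, and $\nu$ is a $B$-ergodic measure other than Lebesgue measure. The difference of two nearby points of $\T^d$ is regarded as a short vector in $\R^d$.

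Fix a Galois number field $\K\subset\mathbb C$ containing the eigenvalues $\alpha_j$ of $A$ and $\beta_i$ of $B$. Choose non-zero columns $e_j$ and rows $e_i^*$ over $\K$ with $Ae_j=\alpha_je_j$ and $e_i^*B=\beta_ie_i^*$. For a matrix $M$ write $M_{ij}=e_i^*Me_j$. Let $\chi_j=\log|\alpha_j|$ and $\chi=\min_j|\chi_j|$, and call $j$ \emph{unstable} if $\chi_j>0$. Let $\pi$ be the projection onto the unstable space $E^u$ of $A$ along the stable space. \emph{Height} means logarithmic Weil height. By Liouville's inequality, a non-zero $q\in\K$ of height at most $H$ satisfies $\log|q|=O(H)$.

Total irreducibility has three consequences that we use repeatedly. No ratio of two distinct eigenvalues is a root of unity. No non-zero power of the matrix preserves a non-trivial proper rational subspace. And if $\xi\neq0$ is an integer row vector, the vectors $\xi A^t$ are linearly independent when $t$ runs over a $d$-term arithmetic progression.

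Fix a small $r_0>0$. For an integer interval $I=[a,b]$, put $|I|=b-a$. The \emph{empirical measure} of $x$ over $I$ is $|I|^{-1}\sum_{a\le t<b}\delta_{A^tx}$. The \emph{Bowen ball} of $x$ over $I$ consists of the points $x'$ with $\dist(A^tx,A^tx')\le r_0$ for all $t\in I$. We use the same terms for $B$. By the Brin--Katok theorem \cite{BK} in its two-sided form, for $\mu$-a.e.\ $x$,
\begin{equation}\label{eq:BK}
\mu\{x':\dist(A^tx,A^tx')\le 2r_0\text{ for }|t|\le n\}=e^{-2hn+o(n)}.
\end{equation}
A compact set is \emph{good} for $\mu$ if, uniformly on it, \eqref{eq:BK} holds and the empirical measures over $[0,n]$ and $[-n,0]$ converge to $\mu$. By Egorov's theorem there are good sets of measure arbitrarily close to $1$. We write $G$ and $G'$ for good sets of $\mu$ and $\nu$. These notions do not change when $A$ or $B$ is inverted.

Many objects depend on an integer $N\to\infty$, which may be restricted to a subsequence and is often omitted from the notation. A sequence of sets $F_N\subseteq G$ is \emph{large} if $\mu(F_N)\geq e^{-o(N)}$.

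\subsection{Positive entropy}

\begin{prop}\label{prop:flat}
Let $h>0$. Let $f$ be a $C^\infty$ map into $\T^d$, defined near a compact set $E\subseteq G$, with $f(E)\subseteq G'$. Then all derivatives of $f$ of order at least two vanish $\mu$-a.e.\ on $E$.
\end{prop}

\begin{prop}\label{prop:exp}
Let $h>0$. There is an integer $K=K(A,B,\mu,\nu)$ with the following property. Let $F_N$ be large, let $y_N:F_N\to G'$ be maps, and let $g_N$ be real matrices with $\|g_N\|\le e^{O(N)}$. Suppose that, for some $s_0>0$ and every $C$,
\begin{equation}\label{eq:lin}
y_N(x')-y_N(x)=g_N(x'-x)+O(e^{-CN})\pmod{\Z^d}
\end{equation}
whenever $x,x'\in F_N$ and $|x'-x|\le e^{-s_0N}$. Then there is an $s$ such that, for all $i,j$ and all $m\in\Z$,
\[
\beta_i^{mN}(g_N)_{ij}=\sum_{p=1}^{K}q_{p,N}\,\alpha_j^{k_{p,N}}+O(e^{sN}).
\]
Here $q_{p,N}\in\K$ has height $o(N)$ and $k_{p,N}=O(N)$ is an integer. These sequences and the implied constants may depend on $m$, but $s$ does not.
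\end{prop}

\subsection{Sums of few monomials}

Proposition \ref{prop:exp} is easiest to use in a valued field of the kind introduced by A.~Robinson. Fix a non-principal ultrafilter on $\mathbb N$. For a complex sequence $z=(z_N)$ with $|z_N|\le e^{O(N)}$, let
\[
\deg z=\lim\frac1N\log|z_N|,
\]
the limit being taken along the ultrafilter. These sequences, modulo those of degree $-\infty$, form a field $\F$, and $e^{\deg}$ is a non-archimedean absolute value on it.

Let $\alpha\in\K$ be an algebraic unit with $|\alpha|\neq1$. An \emph{$\alpha$-monomial} is an element $(q_N\alpha^{k_N})$ of $\F$, where $k_N=O(N)$ and $q_N\in\K^\times$ has height $o(N)$ along the ultrafilter. By Liouville's inequality its degree is $\lim (k_N/N)\log|\alpha|$. The monomials form a multiplicative group, and the sum of two monomials of equal degree is zero or a monomial of that degree.

Let $\F_\alpha$ be the closure in $\F$ of the finite sums of monomials. Each of its elements has a unique expansion in monomials of distinct degrees, with finitely many terms above any given degree. The geometric series shows that $\F_\alpha$ is a field. If $\alpha\sim\beta$, then $\alpha$ and $\beta$ have the same monomials.

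\begin{lem}\label{lem:mono}
Let $\beta\in\K$ be a unit with $|\beta|\ne1$, let $b=(\beta^N)\in\F$, and let $0\neq c\in\F$. Suppose that for every $m\in\Z$ there is a sum $P_m$ of at most $K$ $\alpha$-monomials with $\deg(cb^m-P_m)\le s$. Then $\alpha\sim\beta$, and $c$ is a sum of at most $K$ monomials.
\end{lem}

\begin{proof}
We may assume $\deg b>0$. As $m\to\infty$ we have $P_{m+1}/P_m\to b$ and $P_mb^{-m}\to c$, so $b,c\in\F_\alpha$. Write $b=b_0(1+z)$, where $b_0$ is a monomial and $\deg z<0$. Then
\begin{equation}\label{eq:binom}
c(1+z)^m=\sum_{p}\binom mp cz^p
\end{equation}
has at most $K$ terms of degree greater than $s-m\deg b$.

Suppose $z\neq0$. For $0\le l\le K$, the term of \eqref{eq:binom} in degree $\deg(cz^l)$ is a polynomial in $m$. This polynomial has degree exactly $l$, since only the summands with $p\le l$ contribute to it. So for large $m$ all these $K+1$ terms are non-zero, which is a contradiction. Hence $z=0$, and letting $m\to\infty$ shows that $c$ has at most $K$ terms.

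We now have $b=(q_N\alpha^{k_N})$. The numbers $\beta^N-q_N\alpha^{k_N}$ have height $O(N)$ and degree $-\infty$, so they vanish along the ultrafilter. Thus $\beta^N\alpha^{-k_N}$ has height $o(N)$ along the ultrafilter. If $\alpha\not\sim\beta$, then by Dirichlet's unit theorem the height of $\beta^n\alpha^{-k}$ is comparable to $|n|+|k|$. Therefore $\alpha\sim\beta$.
\end{proof}

\subsection{Zero entropy}

\begin{prop}\label{prop:flag}
Suppose that $\mu$ and $\nu$ are non-atomic and have zero entropy. Let $f$ be an analytic diffeomorphism of $\T^d$ with $f\mu\not\perp\nu$. Then there are $A$-invariant subspaces $0=V_0\subsetneq V_1\subsetneq\dots\subsetneq V_r=\R^d$ and $B$-invariant subspaces $V_k'$ such that $Df(x)V_k=V_k'$ for all $x$ and $k$. On each quotient $V_k/V_{k-1}$, all eigenvalues of $A$ have the same modulus.
\end{prop}

\begin{prop}\label{prop:trans}
Let $h=0$ and let $\mu'$ be an $A$-invariant measure of zero entropy. Let $g(x)=x+\tau+q(x)$, where $q:\T^d\to E^u$ is analytic. If $g\mu\not\perp\mu'$, then $g$ is translation by a rational point.
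\end{prop}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Up to a null set, $E$ is a countable union of compact sets which lie in a good set and are mapped into a good set. So we may assume that $E$ is compact, $E\subseteq G$ and $f(E)\subseteq G'$. Part (1) is then Proposition \ref{prop:flat}.

For (2), suppose that $(Df)_{ij}\ne0$ on a subset of positive measure. Shrink $E$ so that this and the conclusion of (1) hold at all its points. Given $\delta_N\to0$, a covering argument gives $x_N\in E$ such that the sets $F_N=\{x\in E:|x-x_N|\le e^{-\delta_NN}\}$ are large. Put $g_N=Df(x_N)$. On the ball of radius $e^{-\delta_NN}$ about $x_N$ we have $\|Df-g_N\|\le C_re^{-r\delta_NN}$ for every $r$. If $\delta_N\to0$ slowly enough, this is $O(e^{-CN})$ for every $C$, and \eqref{eq:lin} holds with $y_N=f$. Proposition \ref{prop:exp} and Lemma \ref{lem:mono} give $\alpha_j\sim\beta_i$.

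Now let $f$ be an analytic local diffeomorphism and let $U$ be connected. By (1), $Df$ is a constant matrix $L$. By (2), $(L_{ij})$ is block diagonal with respect to the $\sim$-classes of eigenvalues. By Proposition \ref{prop:exp} and Lemma \ref{lem:mono}, the entries of the block belonging to $\alpha$, viewed as constant sequences, lie in $\F_\alpha$. The same then holds for the inverse block. Distinct eigenvalues of $A$ in one class have distinct moduli, since otherwise their ratio would be a root of unity. The same is true for $B$.

Form a directed graph on the eigenlines of $A$ and of $B$, with an edge $j\to i$ for each non-zero entry of $L$ and an edge $i\to j$ for each non-zero entry of $L^{-1}$. We claim that, for every $r$, there are at most $K$ paths
\[
j_0\to i_1\to j_1\to\dots\to i_r\to j_r\to i_{r+1}
\]
with given endpoints.

Shrink $E$ so that $f$ is injective near $E$, and $f(\mu|_E)$ and $\nu|_{fE}$ are bounded by multiples of each other. Fix positive reals $s_1,t_1,\dots,s_r,t_r$ and consider
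\[
y_N=fA^{m_r}f^{-1}B^{n_r}\cdots fA^{m_1}f^{-1}B^{n_1}f .
\]
Let $F_N$ be the set of $x\in E$ for which each application of $B^{n_p}$ lands in $fE$ and each application of $A^{m_p}$ lands in $E$. By the mean ergodic theorem we can choose $n_p=t_pN+O(\sqrt N)$ and $m_p=s_pN+O(\sqrt N)$, one after another, so that $\mu(F_N)$ is bounded below. Then \eqref{eq:lin} holds, for large $s_0$, with
\[
g_N=LA^{m_r}L^{-1}B^{n_r}\cdots LA^{m_1}L^{-1}B^{n_1}L .
\]
So each entry of $g_N$ is a sum of at most $K$ monomials.

That entry is also a sum over paths. A path contributes the product of two factors. The first is a non-zero complex constant lying in $\F_\alpha$, which does not depend on the $s_p,t_p$. The second is a monomial of degree
\[
\sum_{p=1}^r\bigl(t_p\log|\beta_{i_p}|+s_p\log|\alpha_{j_p}|\bigr).
\]
Distinct paths with the same endpoints give distinct linear forms in the $s_p,t_p$. Choose these parameters outside a suitable countable union of affine hyperplanes. Then the leading term of each contribution has a degree which occurs in no other contribution. The entry therefore has at least as many terms as there are paths, and the claim follows.

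Since $L$ and $L^{-1}$ are invertible, the graph contains the graph of a permutation of its vertices. Suppose $L$ had a non-zero entry outside this permutation. We could place that edge at any of the $r+1$ available positions in a path, and use the permutation at all other positions. This gives $r+1$ distinct paths, which is impossible for $r\geq d^2K$. So $L$ maps eigenlines of $A$ to eigenlines of $B$, and $L^{-1}BL$ commutes with $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $h>0$. By Theorem \ref{thm:smooth}, $f$ is affine and its linear part $L$, which lies in $GL_d(\Z)$, conjugates $B$ to a matrix commuting with $A$. Hence $L^{-1}BL=P(A)$ for a rational polynomial $P$, and $P(\alpha_1)^b=\alpha_1^a$ for some non-zero $a,b$. Galois conjugation gives $P(A)^b=A^a$.

Now let $h=0$. By \eqref{eq:BK} and hyperbolicity, an ergodic measure has zero entropy exactly when its local dimension is zero almost everywhere, and otherwise its lower local dimension is positive almost everywhere. Since $f\mu\not\perp\nu$, the measure $\nu$ is non-atomic and has zero entropy. Apply Proposition \ref{prop:flag}.

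Write $f(x)=Lx+p(x)$ with $L\in GL_d(\Z)$ and $p:\T^d\to\R^d$. Since $L$ is the average of $Df$, we have $LV_k=V_k'$. Replace $f,B,\nu$ by $L^{-1}f$, $L^{-1}BL$, $L^{-1}\nu$. Then $L$ is the identity and $B$ preserves every $V_k$.

We show that $AB=BA$. Draw an arrow $j\to j'$ when $Be_j$ has a non-zero $e_{j'}$-coordinate. The Galois group preserves the arrows and is transitive on the indices. So the number of indices reachable from $j$ does not depend on $j$, and therefore every arrow lies on a cycle. Each $V_k\otimes\mathbb C$ is $B$-invariant and spanned by some of the $e_j$, so the two ends of an arrow belong to the same quotient $V_k/V_{k-1}$. Thus $j\to j'$ implies $|\alpha_j/\alpha_{j'}|=1$, and the same holds for all conjugates of this unit. By Kronecker's theorem it is a root of unity, so $j=j'$. Hence $B$ is diagonal in the basis $(e_j)$.

Next, $p$ modulo $V_1$ is constant along the cosets of $V_1$, and these are dense in $\T^d$. Hence $f(x)=x+\tau+q(x)$ with $q:\T^d\to V_1$. Inverting $A$ if necessary, we may assume $V_1\subseteq E^u$. By Poincar\'e recurrence there is an $n\geq1$ with $f^{-1}B^nf\mu\not\perp\mu$. The map $g=B^{-n}f^{-1}B^nf$ has the same form as $f$, and $g\mu\not\perp B^{-n}\mu$. Since $AB=BA$, the measure $B^{-n}\mu$ is $A$-invariant with zero entropy. By Proposition \ref{prop:trans}, $g(x)=x+t$ with $t$ rational. That is,
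\[
B^nf(x)=f(B^nx+B^nt).
\]
It follows that the bounded set $q(\T^d)-q(\T^d)$ is mapped onto itself by $B^n$. By hyperbolicity it is $\{0\}$, so we may take $q=0$. Then $(B^n-1)\tau=B^nt$, and $\tau$ is rational.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stab}]
Apply Theorem \ref{thm:main} with $B=A$ and $\nu=\mu$. The group consists of affine maps whose linear parts normalize the field $\Q[A]$. The translations in it form a closed $A$-invariant proper subgroup of $\T^d$, which is finite. By the unit theorem the group is therefore finitely generated and virtually abelian.

Let $h>0$. Suppose that $g$ preserves $\mu$, and that its linear part $L$ lies in $\Q[A]$ and has infinite order. It suffices to show that a non-zero power of $L$ is a power of $A$. By Kronecker's theorem $Le_j=\lambda e_j$ with $|\lambda|\neq1$ for some $j$. Take $\mu(G)>1/2$. For each $n\in\Z$, apply Proposition \ref{prop:exp} to $y_N=g^{nN}$ on $G\cap g^{-nN}G$. By Lemma \ref{lem:mono}, $(\lambda^{nN})$ is a sum of at most $K$ $\alpha_j$-monomials. A second application of the lemma, with $c=1$ and $\beta=\lambda$, gives $\lambda\sim\alpha_j$, as required.
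\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:other} and \ref{cor:conj}]
If a $g$-invariant measure is not singular to $\mu$, then $g^n\mu\not\perp\mu$ for some $n\geq1$, by recurrence. Theorem \ref{thm:main} then says that $g^n$ is affine.

For Corollary \ref{cor:conj}, let $\mu$ and $\nu$ be the images of the common measure under $\varphi^{-1}$ and $\psi^{-1}$. The first assertion is Theorem \ref{thm:smooth} for $f=\psi^{-1}\varphi$. The second follows from Corollary \ref{cor:stab}, since $A$ and $\varphi^{-1}T\varphi$ both preserve $\mu$.
\end{proof}

\section{Cubes in sets of typical points}\label{sec:cubes}

In this section $h>0$. We use two standard facts about a hyperbolic automorphism \cite[Chapter 8]{Walters}. First, entropy is upper semicontinuous on the invariant measures. Second, let $\mathcal C$ be a closed convex set of probability measures whose invariant members have entropy at most $H$. Then the points whose empirical measure over $[0,n]$ lies in $\mathcal C$ can be covered by $e^{Hn+o(n)}$ Bowen balls over $[0,n]$. The second fact is Misiurewicz's proof of the variational principle, applied to a maximal separated set of such points.

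\subsection{Digits}

Let $\{x\}\in[0,1)^d$ represent $x\in\T^d$. For $I=[a,b]$ define
\[
J_I(x)=A^{-a}\{A^ax\}-A^{-b}\{A^bx\}\in\Z^d .
\]
This vector plays the role of a block of digits of $x$. It is additive over adjacent intervals. For unstable $j$, its $e_j$-coordinate is $O(e^{-\chi_ja})$.

On a Bowen ball over $I$ the function $J_I$ takes $O(1)$ values. Conversely, if $J_I(x)=J_I(x')$ and $z=\{A^ax\}-\{A^ax'\}$, then $A^{b-a}z=\{A^bx\}-\{A^bx'\}$. If $z$ and $A^{b-a}z$ are both short, then by hyperbolicity so are all the intermediate iterates. Hence each level set of $J_I$ is covered by $O(1)$ Bowen balls.

A \emph{window} is a sequence of integer intervals $[a_N,b_N]$ such that $a_N/N$ and $b_N/N$ converge to distinct real numbers. It is \emph{positive} if both limits are positive. The empirical measures of points of $G$ over a window converge uniformly to $\mu$. So by the two facts above,
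\begin{equation}\label{eq:count}
|J_I(G)|\le e^{h|I|+o(N)}.
\end{equation}
This also holds, trivially, when $|I|=o(N)$.

\begin{lem}\label{lem:fiber}
Let $F$ be large, let $I_1,\dots,I_k$ be positive windows with disjoint interiors, and let $C>0$. There is a set $F'\subseteq F$ on which $(J_{I_1},\dots,J_{I_k})$ takes $e^{h\sum|I_l|-o(N)}$ values, and such that for $x_0,x\in F'$,
\[
x-x_0=\pi\Delta(x)+O(e^{-CN}),\qquad\text{where}\quad \Delta(x)=\sum_l\bigl(J_{I_l}(x)-J_{I_l}(x_0)\bigr).
\]
\end{lem}

\begin{proof}
Take an integer $T>C/\chi$ such that the windows lie in $[0,TN]$. By \eqref{eq:BK}, each level set of $J_{[-TN,TN]}$ meets $G$ in a set of measure at most $e^{-2hTN+o(N)}$. So this function takes at least $e^{2hTN-o(N)}$ values on $F$.

Cut $[-TN,TN]$ at $0$ and at the endpoints of the windows. By additivity, \eqref{eq:count} and the pigeonhole principle, there is an $F'\subseteq F$ with the stated number of values on which $J_I$ is constant for each piece $I$ other than the windows. The formula for $x-x_0$ follows from
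\begin{align*}
\pi\{x\}&=\pi J_{[0,TN]}(x)+O(e^{-\chi TN}),\\
(1-\pi)\{x\}&=-(1-\pi)J_{[-TN,0]}(x)+O(e^{-\chi TN}).\qedhere
\end{align*}
\end{proof}

\begin{lem}\label{lem:span}
There is an $\epsilon_0>0$, depending only on $A$ and $\mu$, with the following property. For every window $I$ and all large $N$, no subset of $J_I(G)$ with at least $e^{(h-\epsilon_0)|I|}$ elements lies in an affine hyperplane.
\end{lem}

\begin{proof}
Suppose not. Shifting the windows and diagonalizing, we obtain, for infinitely many $n$, sets $X_n\subseteq\T^d$ with three properties. Their empirical measures over $[0,n]$ converge uniformly to $\mu$. The set $J_{[0,n]}(X_n)$ has $e^{hn-o(n)}$ elements. Its differences span a subspace $W_n$ of some fixed dimension $r<d$. Choose such a sequence with $r$ as small as possible. Since $h>0$, we have $r\geq1$.

Fix $0<\theta<1$ and let $n'=\lfloor\theta n\rfloor$. Because $\mu$ is ergodic, the empirical measures over $[0,n']$ and $[n',n]$ also converge uniformly to $\mu$. So $J_{[n',n]}$ takes at most $e^{h(n-n')+o(n)}$ values on $X_n$, and on one of its level sets $J_{[0,n']}$ takes $e^{hn'-o(n)}$ values. The differences of these values lie in $W_n$. By minimality of $r$ they span $W_n$ for large $n$. Thus $W_n$ has a basis of integer vectors of norm $e^{O(\theta n)}$. The same argument at the other end of $[0,n]$ gives such a basis for $A^nW_n$.

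Let $w_n$ be a primitive integer vector spanning $\bigwedge^rW_n$. As $\theta$ was arbitrary, $w_n$ and $A^nw_n$ have norm $e^{o(n)}$. Decompose $w_n$ along the eigenspaces of $\bigwedge^rA$. By Liouville's inequality each non-zero component has norm at least $e^{-o(n)}$. So for large $n$, every eigenvalue which occurs has modulus at most $1$. These eigenvalues form a Galois-invariant set of units, so they are roots of unity. Then a power of $A$ preserves $W_n$, which is impossible.
\end{proof}

A \emph{frame} for $I=[a,a+\ell]$ is an invertible matrix $Z$ whose columns have the form $A^a(z-z')$ with $z,z'\in J_I(\T^d)$. Its entries are integers of size $e^{O(\ell)}$. Fix $c=c(A)$ such that, for large $\ell$,
\begin{equation}\label{eq:frame}
\|A^{\pm\ell}\|,\quad\|Z^{\pm1}\|,\quad|\det Z|\quad\text{and the number of frames are at most }e^{c\ell}.
\end{equation}

\subsection{The edges of a cube}

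The next lemma is where we use that $\nu$ is not Lebesgue measure.

\begin{lem}\label{lem:cube}
For every $\epsilon>0$ there are an integer $K_0$, a neighbourhood $\mathcal V$ of $\nu$, and sets $\Omega_n\subseteq\T^d$ with the following properties.
\begin{enumerate}
\item For large $n$, $\Omega_n$ is covered by $e^{\epsilon n}$ Bowen balls for $B$ over $[0,n]$.
\item Suppose that all the points $y+\sum_l\omega_lw_l$, $\omega\in\{0,1\}^{K_0}$, have their $B$-empirical measures over $[0,n]$ in $\mathcal V$. Then $w_l\in\Omega_n$ for some $l$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathrm e(\cdot)$ be the standard character of $\R/\Z$, and let $\|\cdot\|$ denote distance to $\Z$. Choose an integer row $\xi\ne0$ such that $\zeta=\int \mathrm e(\xi y)\,d\nu(y)$ has modulus $\kappa>0$. Let $\delta>0$ satisfy $2\delta h_{\rm top}(B)<\epsilon$. For large $H$, the function
\[
\psi(y)=\Bigl|\frac1H\sum_{0\le t<H}\mathrm e(\xi B^ty)-\zeta\Bigr|
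\]
satisfies $\int\psi\,d\nu<\delta\kappa/2$. By Szemer\'edi's theorem \cite{Sz} we may also assume that every subset of $[0,H)$ of density at least $\kappa/4$ contains a $d$-term progression. Let $\mathcal V$ consist of the measures for which the integral of $\psi$ is less than $\delta\kappa/2$.

For each $d$-term progression $P\subseteq[0,H)$, the homomorphism $w\mapsto(\xi B^tw)_{t\in P}$ of $\T^d$ has finite kernel. Let $\Gamma$ be a finite $B$-invariant group containing all these kernels.

Consider a cube $(y_\omega)$ as in (2). For all but $\delta n$ of the times $0\le s<n$, the average of $\psi(B^sy_\omega)$ over $\omega$ is at most $\kappa/2$. For such $s$,
\[
\frac1H\sum_{0\le t<H}\ \prod_l\Bigl|\frac{1+\mathrm e(\xi B^{s+t}w_l)}2\Bigr|\geq\frac\kappa2 .
\]
So the product is at least $\kappa/4$ for all $t$ in some $d$-term progression $P$. Since $|1+\mathrm e(u)|/2\le \exp(-\|u\|^2)$, we obtain $\sum_l\sum_{t\in P}\|\xi B^{s+t}w_l\|^2\le d\log(4/\kappa)$. Therefore
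\[
\sum_l\dist(B^sw_l,\Gamma)^2\le C_0,
\]
where $C_0$ does not depend on $K_0$. Given $\rho>0$, take $K_0\geq C_0/(\delta\rho^2)$. Then for some $l$, the point $B^sw_l$ is within $\rho$ of $\Gamma$ for at least $(1-2\delta)n$ of the times $s<n$. Let $\Omega_n$ be the set of all points with this property.

It remains to choose $\rho$. The measures giving mass at least $1-2\delta$ to the closed $\rho$-neighbourhood of $\Gamma$ form a closed convex set. As $\rho\to0$, these sets decrease to one whose invariant members have entropy at most $2\delta h_{\rm top}(B)<\epsilon$. By upper semicontinuity, (1) holds for small $\rho$.
\end{proof}

\begin{lem}\label{lem:edges}
Let $K_0$ and $\Omega_n$ be as in Lemma \ref{lem:cube}. Let $F'$ and $\Delta$ be given by Lemma \ref{lem:fiber} for $K_0$ windows. Let $n=n_N\to\infty$, let $y=y_N\in\T^d$, and let $\Lambda=\Lambda_N$ be real matrices. Suppose that the $B$-empirical measures of $y+\Lambda\Delta(x)$ over $[0,n]$ converge to $\nu$, uniformly in $x\in F'$. Then for large $N$ there are an index $l$, a vector $z_0\in J_{I_l}(G)$ and a set $S\subseteq J_{I_l}(G)$ such that
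\[
|S|\geq e^{h|I_l|-o(N)}\qquad\text{and}\qquad\Lambda(S-z_0)\subseteq\Omega_n\pmod{\Z^d}.
\]
\end{lem}

\begin{proof}
Let $Q\subseteq\prod_lJ_{I_l}(G)$ be the set of values of $(J_{I_l})_l$ on $F'$. By \eqref{eq:count}, $Q$ has density $\rho=e^{-o(N)}$ in the product, and the $l$-th factor has $e^{h|I_l|+o(N)}$ elements.

Choose two points $(z_l^0)_l$ and $(z_l^1)_l$ of the product independently and uniformly. By $K_0$ applications of the Cauchy--Schwarz inequality, with probability at least $\rho^{2^{K_0}}$ all the points $(z_l^{\omega_l})_l$ lie in $Q$. In that event Lemma \ref{lem:cube} gives $\Lambda(z_l^1-z_l^0)\in\Omega_n$ for some $l$. So for one value of $l$ this inclusion has probability $e^{-o(N)}$. Now fix a suitable value $z_0$ of $z_l^0$.
\end{proof}

\subsection{Smooth functions on typical points}

\begin{lem}\label{lem:smooth}
Let $\phi$ be a complex $C^\infty$ function defined near a compact set $E\subseteq G$.
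\begin{enumerate}
\item If $\phi=0$ on $E$, then all derivatives of $\phi$ vanish $\mu$-a.e.\ on $E$.
\item Suppose $D\phi\neq0$ on a subset of $E$ of positive measure. Then there is a compact $E'\subseteq E$ of positive measure with the following property. For every $\delta>0$ there is a $\gamma>0$ such that $\mu(E'\cap\phi^{-1}D)\le e^{-\gamma N}$ for all large $N$ and all discs $D$ of radius $e^{-\delta N}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\partial_j$ denote the derivative along $e_j$. We use multi-indices $\mathbf a$ supported on the unstable indices, and put $\wt(\mathbf a)=\sum a_j\chi_j$. We first show that the property in (2) holds for every compact $E'\subseteq E$ which satisfies, for some unstable $j$,
\begin{equation}\label{eq:star}
\begin{gathered}
\partial_j\phi\neq0\text{ everywhere on }E',\\
\partial^{\mathbf a}\phi=0\text{ on }E'\text{ whenever }|\mathbf a|\geq2\text{ and }\wt(\mathbf a)\le\chi_j .
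\end{gathered}
\end{equation}

If it fails then, along a subsequence, there are large sets $F\subseteq E'$ on which $\phi$ varies by at most $2e^{-\delta N}$. Choose $\chi'>\chi_j$ so that no weight lies in $(\chi_j,\chi')$, and choose $s>0$ with $s\chi'<\delta$. Let $a=\lfloor sN\rfloor$ and $\ell=\lfloor\eta N\rfloor$, with $\eta$ small. Apply Lemmas \ref{lem:fiber} and \ref{lem:span} to the window $[a,a+\ell]$. We obtain $x_0\in F$ and a frame $Z$ such that, for each column $u$ of $\pi A^{-a}Z$, the point $x_0+u$ is within $O(e^{-\chi'a})$ of $F$.

The coordinates of $u$ satisfy $u^{\mathbf a}=O(e^{-\wt(\mathbf a)a})$. So Taylor's formula and \eqref{eq:star} give $D\phi(x_0)u=O(e^{-\chi'a})$. By \eqref{eq:frame},
\[
D\phi(x_0)\pi A^{-a}=O(e^{c\ell-\chi'a}).
\]
Evaluating at $e_j$ gives $e^{-\chi_ja}=O(e^{c\ell-\chi'a})$, which is false for small $\eta$.

To prove (1), suppose that some $\partial^{\mathbf a}\phi$ does not vanish a.e.\ on $E$. Choose such an $\mathbf a$ of least weight and, subject to this, of greatest order. Write $\partial^{\mathbf a}=\partial_j\partial^{\mathbf b}$. There is a compact set of positive measure on which $\partial^{\mathbf b}\phi$ vanishes and satisfies \eqref{eq:star}. This contradicts what we have just shown. So all derivatives in unstable directions vanish a.e.\ on $E$. Inverting $A$ gives the same for stable directions. In particular $D\phi=0$ a.e.\ on $E$, and (1) follows by induction on the order.

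For (2), inverting $A$ if necessary, there is an unstable $j$ such that $\partial_j\phi$ does not vanish a.e.\ on $E$. Take one with $\chi_j$ least. A derivative $\partial^{\mathbf a}\phi$ as in \eqref{eq:star} is a derivative of some $\partial_{j'}\phi$ with $0<\chi_{j'}<\chi_j$. By (1) it vanishes a.e.\ on $E$. So \eqref{eq:star} holds on a compact set of positive measure.
\end{proof}

\subsection{Vanishing of the higher derivatives}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
Put $\phi_{ij}=(Df)_{ij}$, and suppose that the proposition fails. By Lemma \ref{lem:smooth}(1) we can shrink $E$, keeping $\mu(E)>0$, so that each pair $(i,j)$ is of one of two kinds. It is \emph{flat} if all derivatives of $\phi_{ij}$ of positive order vanish on $E$, and \emph{curved} if $D\phi_{ij}$ vanishes nowhere on $E$. We can arrange that at least one pair is curved.

Inverting $A$ or $B$ if necessary, some curved pair has $|\alpha_j|>1$ and $|\beta_i|>1$. Among such pairs, let $(i_0,j_0)$ maximize $\log|\beta_i|/\chi_j$, and call the maximum $\rho$. Write $\phi=\phi_{i_0j_0}$. Choose $\theta>0$ with
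\begin{equation}\label{eq:theta}
2\theta\max_j\chi_j<\chi(\rho-2\theta).
\end{equation}
Shrink $E$ as in Lemma \ref{lem:smooth}(2), and let $\gamma$ correspond to $\delta=\theta\chi/2$. Apply Lemma \ref{lem:cube} with $\epsilon=\gamma/(3d)$. Take $\eta>0$ with $K_0\eta<\theta$ and $c\eta<\min(\gamma/3,\delta)$. Choose $K_0$ disjoint windows $I_l=[a_l,a_l+\ell]$ inside $[(\rho-2\theta)N,(\rho-\theta)N]$, where $\ell=\lfloor\eta N\rfloor$.

Call a real matrix $\Lambda$ \emph{special} if, for some $l$ and some frame $Z$ for $I_l$, the columns of $\Lambda A^{-a_l}Z$ have norm at most $r_0$ and lie in $\Omega_N$. Sort the special matrices according to $l$, $Z$ and the Bowen balls containing the columns. There are at most $K_0e^{c\ell+d\epsilon N}$ classes.

If two vectors $w,w'$ of norm at most $r_0$ lie in one Bowen ball over $[0,N]$, then $|B^t(w-w')|\le2r_0$ for $0\le t\le N$, by induction on $t$. So matrices $\Lambda,\Lambda'$ in the same class satisfy $B^N(\Lambda-\Lambda')A^{-a_l}=O(e^{c\ell})$. Since $|\beta_{i_0}|^N|\alpha_{j_0}|^{-a_l}\geq e^{\theta\chi N}$, their $(i_0,j_0)$ entries differ by at most $e^{-\delta N}$. By the choice of $\gamma$, the set of $x\in E$ for which $Df(x)\pi$ is special has measure tending to zero. Its complement $F$ in $E$ is therefore large.

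Apply Lemma \ref{lem:fiber} to $F$ and the windows $I_l$, with $C$ large. Fix $x_0\in F'$ and put $\Lambda=Df(x_0)\pi$. For $x\in F'$, write $u=\pi\Delta(x)=\sum u_je_j$. Then $u_j=O(e^{-\chi_j(\rho-2\theta)N})$, and
\[
e_i^*\bigl(f(x_0+u)-f(x_0)-Df(x_0)u\bigr)=\sum_{j\text{ unstable}}u_j\int_0^1\bigl(\phi_{ij}(x_0+tu)-\phi_{ij}(x_0)\bigr)\,dt .
\]
A flat pair contributes $O(|u|^r)$ for every $r$. A curved pair contributes $O(|u_j||u|)$. When $|\beta_i|>1$, this is $o(|\beta_i|^{-N})$ by \eqref{eq:theta} and the definition of $\rho$. It follows that the $B$-orbits of $f(x)$ and of $f(x_0)+\Lambda\Delta(x)$ stay within $o(1)$ of each other over $[0,N]$.

Since $f(x)\in G'$, Lemma \ref{lem:edges} applies with $n=N$. By Lemma \ref{lem:span}, the set $S-z_0$ contains $d$ independent vectors. Their images under $\Lambda$ are short and lie in $\Omega_N$. So $\Lambda$ is special, contrary to $x_0\in F$.
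\end{proof}

\subsection{Expansions with few terms}

\begin{proof}[Proof of Proposition \ref{prop:exp}]
We treat unstable $j$; the other case follows by inverting $A$. Let $\chi_B=\min_i\bigl|\log|\beta_i|\bigr|$ and fix an integer $C_1>5c/\chi_B$. Let $K_0$ be given by Lemma \ref{lem:cube} for $\epsilon=\epsilon_0/(4C_1)$. It depends only on $A,B,\mu,\nu$.

Fix $m$ and put $M=B^{mN}g_N\pi$. Let $0<\eta<1$ and $\ell=\lfloor\eta N\rfloor$. Let $k_1$ be the least integer with $k_1\eta>s_0/\chi$. Choose $k_2>k_1$, with $k_2\eta$ bounded independently of $\eta$, such that $\|MA^{-k_2\ell}\|\le1$ for large $N$. Call $k$ \emph{regular} if $MA^{-k\ell}$ is within $e^{-4c\ell}$ of a rational matrix $R_k$ whose entries have a common denominator at most $e^{c\ell}$.

We claim that for large $N$ fewer than $K_0$ integers in $[k_1,k_2)$ are irregular. Otherwise some fixed $K_0$ of them are irregular along a subsequence. Apply Lemma \ref{lem:fiber} to $F_N$ and the corresponding windows $[k\ell,(k+1)\ell]$, with $C$ large. The set $F'$ has diameter less than $e^{-s_0N}$. Put
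\[
\Lambda=B^{-C_1\ell}M,\qquad y=B^{mN-C_1\ell}y_N(x_0),\qquad n=2C_1\ell .
\]
By \eqref{eq:lin}, the $B$-orbit of $y+\Lambda\Delta(x)$ over $[0,n]$ is within $o(1)$ of the orbit of $y_N(x)\in G'$ over the window $[mN-C_1\ell,mN+C_1\ell]$. So Lemma \ref{lem:edges} applies, and gives a set $S$ for one of our values of $k$.

The set $\Omega_n$ is covered by $e^{\epsilon_0\ell/2}$ Bowen balls. Hence at least $e^{(h-\epsilon_0)\ell}$ elements of $S-z_0$ are mapped by $\Lambda$ into a single ball. By Lemma \ref{lem:span}, their differences yield a frame $Z$. Two points of a Bowen ball over $[0,2C_1\ell]$ are within $O(e^{-\chi_BC_1\ell})$ of each other at time $C_1\ell$. So $MA^{-k\ell}Z$ is within $O(e^{-\chi_BC_1\ell})$ of an integer matrix. Multiplying by $Z^{-1}$ and using \eqref{eq:frame}, we find that $k$ is regular. This contradiction proves the claim.

For irregular $k\in[k_1,k_2)$ let $R_k$ be an integer matrix nearest to $MA^{-k\ell}$, and put $R_{k_2}=0$. The matrices
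\[
D_k=R_k-R_{k+1}A^\ell\qquad(k_1\le k<k_2)
\]
have norm $O(e^{c\ell})$ and denominator at most $e^{2c\ell}$. If $k$ and $k+1<k_2$ are both regular, then $\|D_k\|\le2e^{-3c\ell}$, so $D_k=0$. Thus at most $2K_0$ of the $D_k$ are non-zero. Telescoping gives
\[
M=R_{k_1}A^{k_1\ell}+O(e^{ck_1\ell})=\sum_kD_kA^{k\ell}+O(e^{sN}),\qquad s=c(s_0/\chi+1).
\]
Taking the $(i,j)$ entry,
\[
\beta_i^{mN}(g_N)_{ij}=\sum_k(D_k)_{ij}\,\alpha_j^{k\ell}+O(e^{sN}).
\]
The coefficients have height $O(\eta N)$ and the exponents are $O(N)$, with all constants independent of $\eta$. Letting $\eta\to0$ slowly with $N$ completes the proof.
\end{proof}

\section{Directions in zero entropy}\label{sec:zero}

In this section $h=0$, so $\mu(B_r(x))=r^{o(1)}$ as $r\to0$ for $\mu$-a.e.\ $x$. Here $B_r(x)$ is the ball of radius $r$ about $x$.

\subsection{The distribution of directions}

Let $V\subsetneq\R^d$ be an $A$-invariant subspace, possibly zero. It embeds in $\T^d$, and each of its cosets is $\mu$-null. Indeed, a coset of positive measure would be preserved by a power of $A$, which acts on it as a hyperbolic affine map. By recurrence its mass would then sit at a single point.

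Let $P=\mathbb P(\R^d/V)$. Let $\sigma_{x,t}$ be the law of the class of $x'-x$ in $P$, when $x'$ is distributed according to $\mu$ conditioned on $B_{e^{-t}}(x)$. Define probability measures on $\T^d\times P$ by
\[
\lambda_T=\int\delta_x\times\Bigl(\frac1T\int_1^{T+1}\sigma_{x,t}\,dt\Bigr)d\mu(x).
\]
Suppose that $\nu$ is also non-atomic with zero entropy, and let $V'\subsetneq\R^d$ be $B$-invariant. Define $\sigma'_{y,t}$ and $\lambda_T'$ in the same way. Let $\lambda$ and $\lambda'$ be weak-$*$ limits of $\lambda_T$ and $\lambda'_T$ along a common sequence $T\to\infty$. A diffeomorphism $f$ with $Df(x)V=V'$ for all $x$ induces a map $\hat f(x,w)=(f(x),Df(x)w)$.

\begin{lem}\label{lem:dir}
The measure $\lambda$ is $\hat A$-invariant. If $f$ is a $C^1$ diffeomorphism with $Df(x)V=V'$ for all $x$, and $f\mu\not\perp\nu$, then $\hat f\lambda\not\perp\lambda'$.
\end{lem}

\begin{proof}
For $C>1$ and $\mu$-a.e.\ $x$, telescoping gives
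\[
\int_1^{T+1}\log\frac{\mu(B_{Ce^{-t}}(x))}{\mu(B_{e^{-t}/C}(x))}\,dt=o(T).
\]
So the ratio tends to $1$ along a set of $t$ of density one. For suitable $C$, the set $f^{-1}B_{e^{-t}}(f(x))$ lies between these two balls.

Choose $E$ with $\mu(E)>0$ and $f(\mu|_E)=\rho\nu$ for a density $\rho$. By the Besicovitch differentiation theorem, for $\mu$-a.e.\ $x\in E$ the measures $f\mu$ and $\nu$, conditioned on $B_r(f(x))$, differ by $o(1)$ in total variation. Moreover $f(x')-f(x)$ is the image of $x'-x$ under an average of $Df$. This average maps $V$ into $V'$ and tends to $Df(x)$ as $x'\to x$.

Hence, for a.e.\ $x\in E$, the difference $Df(x)\sigma_{x,t}-\sigma'_{f(x),t}$ tends to zero weak-$*$ along a set of $t$ of density one. Therefore $\hat f(\lambda_T|_{E\times P})-\rho\lambda_T'\to0$. The first marginals of $\lambda_T$ and $\lambda'_T$ are always $\mu$ and $\nu$, so we may pass to the limit by approximating $1_E$ and $\rho$ in $L^1$ by continuous functions. This gives $\hat f(\lambda|_{E\times P})=\rho\lambda'$. The special case $f=A$, $\nu=\mu$, $V'=V$, $E=\T^d$ gives the invariance.
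\end{proof}

\subsection{Invariant analytic sets}

A \emph{variety} in a compact analytic manifold is the common zero set of a family of real-analytic functions. Descending chains of varieties stabilize, because the ring of analytic functions is Noetherian \cite{Frisch}. Every variety is a finite union of connected analytic submanifolds \cite{BM}.

Given a variety $X\subseteq\T^d\times P$, remove from it a countable union of proper subvarieties whose $\lambda$-measure is as large as possible. Let $\lambda_X$ be the restriction of $\lambda$ to what remains. Call $X$ a \emph{component} of $\lambda$ if $\lambda_X\neq0$. If $0\ne\lambda''\ll\lambda$, then any variety which is minimal among those of positive $\lambda''$-measure is a component of $\lambda$.

The next proof uses a classical way of stretching arcs in invariant sets; compare \cite{Hirsch}.

\begin{lem}\label{lem:var}
Every component of $\lambda$ has the form $\T^d\times Y$. The span of $Y$ is an $A$-invariant subspace of $\R^d/V$ on which all eigenvalues have the same modulus. Also, every proper variety in $\T^d$ is $\mu$-null.
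\end{lem}

\begin{proof}
Let $X$ be a component. The measures $\lambda_X$ of distinct components are mutually singular, and $\hat A$ permutes them. So $\hat A^kX=X$ for some $k\geq1$.

Decompose $\R^d/V$ according to the moduli of the eigenvalues of $A$. Every recurrent point of $A$ in $P$ lies in one of the summands. So $X\subseteq\T^d\times\mathbb P(W)$ for a single summand $W$. On $\mathbb P(W)$ the map $A$ acts through a transformation which is orthogonal for some inner product. The closure $O$ of an $A^k$-orbit in $\mathbb P(W)$ is thus an orbit of a compact linear group. It is a variety, and every $A^k$-orbit in it is dense.

For $\lambda_X$-a.e.\ $(x,w)$ the point $x$ is not periodic. Fix such a pair in $X$, and let $O$ be the orbit closure of $w$. The invariant variety $X'=X\cap(\T^d\times O)$ has infinite projection to $\T^d$. So it contains a smooth arc $(\gamma(t),w(t))$, defined near $t=0$, with $\gamma'\neq0$.

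Decompose $\gamma'$ according to the moduli of the eigenvalues of $A$ on $\R^d$. Passing to a sub-arc, we may assume that each part vanishes either identically or nowhere. Inverting $A$ if necessary, the largest modulus $R$ which occurs is greater than $1$. Along a subsequence, the curves
\[
t\mapsto\hat A^{kn}\bigl(\gamma(R^{-kn}t),\,w(R^{-kn}t)\bigr)
\]
converge locally uniformly to a straight line with constant second coordinate. So $X'$ contains a set $(x_1+H)\times\{w_1\}$, where $H$ is a non-trivial subtorus.

A non-trivial character cannot annihilate $A^{kn}H$ for all $n$ in a $d$-term progression. By Szemer\'edi's theorem it does so only for a set of $n$ of density zero. Hence $A^{kn}H\to\T^d$ along a subsequence, and $X'$ contains a set $\T^d\times\{w_2\}$. By invariance, $X'=\T^d\times O$.

Let $Y=\{w:\T^d\times\{w\}\subseteq X\}$. We have shown that the subvariety $\T^d\times Y$ carries $\lambda_X$, so it equals $X$. The span of $Y$ lies in $W$ and is $A^k$-invariant. It is therefore $A$-invariant, since $A^k$ has simple eigenvalues.

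The same argument without the second factor shows that $\T^d$ is the only component of $\mu$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flag}]
Suppose that proper subspaces $V=V_k$ and $V'=V'_k$ have been constructed. By Lemma \ref{lem:dir} there is a non-zero $\lambda''\ll\lambda$ with $\hat f\lambda''\ll\lambda'$. Let $X$ be a minimal variety of positive $\lambda''$-measure. Then $X$ is a component of $\lambda$. Since $\hat f$ is an analytic diffeomorphism, $\hat fX$ is a component of $\lambda'$.

By Lemma \ref{lem:var}, applied to both systems, $X=\T^d\times Y$ and $\hat fX=\T^d\times Y'$. Thus $Df(x)Y=Y'$ for every $x$. Let $V_{k+1}$ and $V'_{k+1}$ be the preimages in $\R^d$ of the spans of $Y$ and $Y'$, and continue until the whole space is reached.
\end{proof}

\subsection{Maps which move points along unstable leaves}

We use a standard consequence of the Ledrappier--Young theory \cite{LY}, namely that in zero entropy the conditional measures on unstable leaves are point masses. Thus an invariant measure of zero entropy has a conull set which meets each coset of $E^u$ at most once. The same holds for the stable space.

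\begin{proof}[Proof of Proposition \ref{prop:trans}]
For probability measures $\rho,\rho'$ let $\omega(\rho,\rho')$ be the total mass of $\min(\rho,\rho')$. This function is weak-$*$ upper semicontinuous. Write $\mu+t$ for the translate of $\mu$ by $t$, and put $\epsilon=\omega(g\mu,\mu')>0$.

The maps $A^{-n}gA^n(x)=x+A^{-n}\tau+A^{-n}q(A^nx)$ satisfy $\omega(A^{-n}gA^n\mu,\mu')=\epsilon$, and the last summand tends to zero uniformly. So every limit point $t$ of the sequence $A^{-n}\tau$ satisfies $\omega(\mu+t,\mu')\geq\epsilon$.

Suppose there are infinitely many limit points. By the Cauchy--Schwarz inequality in $L^2(\mu')$, among any sufficiently many of them there are two, $t\neq t'$, with $\omega(\mu+t,\mu+t')\geq\epsilon^2/2$. Hence $0$ is a non-isolated point of the closed $A$-invariant set
\[
\{u\in\T^d:\omega(\mu+u,\mu)\geq\epsilon^2/2\}.
\]
Take non-zero points of this set tending to $0$. Iterate each of them, forward or backward, until it leaves $B_{r_0}(0)$, and pass to a limit. This gives a non-zero $u$ in the set which lies on the unstable or the stable leaf of $0$. Then every $\mu$-conull set contains a pair $x,x+u$, which is impossible in zero entropy.

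So there are finitely many limit points, and $A^{-n}\tau$ approaches a periodic orbit. That is, $\tau\in t+E^u$ for a rational point $t$. The measure $\frac12(\mu+(\mu'-t))$ is invariant under a power of $A$ and has zero entropy. Let $X$ be a conull set for it which meets each coset of $E^u$ at most once. Since $g\mu\not\perp\mu'$, both $x$ and $g(x)-t$ lie in $X$ for a set of $x$ of positive $\mu$-measure. These two points lie in the same coset of $E^u$, so they are equal. By the last assertion of Lemma \ref{lem:var}, $g(x)=x+t$ for all $x$.
\end{proof}

\end{document}
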